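# Quasi-Polynomial Time for Sparse Fourier, Rational, and $L_p$ Polynomial Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonconvex function fitting in one variable. Given query access to a signal $x\in\mathbb C^n$ with $\|x\|_2\le 1$, we seek a sum $\hat y$ of $k$ sinusoids with
$$\|x-\hat y\|_2\le\inf_y\|x-y\|_2+\varepsilon,$$
where $y$ ranges over all sums of $k$ sinusoids with arbitrary real frequencies. We show that $\mathrm{poly}(k,\log n,1/\varepsilon)$ queries and time quasi-polynomial in the same parameters suffice. Earlier algorithms assume a frequency gap, return more than $k$ frequencies, or take time exponential in $k$.

The same method gives quasi-polynomial time approximation schemes for rational regression in every $\ell_p$, for $H_2$ and $H_\infty$ model reduction, and for polynomial regression with $0<p<1$ or with any fraction of adversarial outliers. All of these follow from one theorem: up to a small error in each value, *any* separable loss can be minimized over the rational functions of a given degree. For the two polynomial problems, we show that our dependence on $\varepsilon$ is nearly optimal under the Exponential Time Hypothesis.

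## 1 Introduction

An active regression algorithm first chooses where to query a function, and then fits a model to the answers. Meyer, Musco, Musco, Woodruff and Zhou [MMMWZ23] studied the first step for degree $d$ polynomials. They showed that a number of Chebyshev samples near-linear in $d$ suffices in every $L_p$ norm with $p\ge1$, and they named sparse Fourier functions as a further target.

In their setting the second step is a convex program. In the neighboring settings it is not, and computation becomes the main obstacle.

- **Sparse Fourier functions.** Polynomially many queries suffice to fit $k$ sinusoids, but the fit in [CP19] searches an exponentially large net. The polynomial time algorithms of [CKPS16, SSWZ23] lose a constant factor in the error and return $\mathrm{poly}(k)$ frequencies. Guarantees for matrix pencil methods need separated frequencies [Moi15].
- **Robust polynomial regression.** For $0<p<1$, $\tilde O(d/\varepsilon^2)$ queries suffice [MMWY22], but the sampled problem is nonconvex. Random outliers can be handled at any rate below $1/2$ [KKP17]. In general, Arora and Khot [AK03] showed that $2^{d^{\Omega(1)}}$ essentially different polynomials can fit half of the data.
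- **Rational functions.** Standard methods such as IRKA [GAB08] and AAA [NST18] have no global guarantee. Global methods such as [AVD21] take time exponential in the degree. The classical exceptions are real minimax approximation, which is quasiconvex, and the Hankel norm [Glo84].

This leads to two questions:

1. Can a near-optimal model of exactly the prescribed size be found in subexponential time, with no assumption on the noise?
2. How must the running time depend on the accuracy?

### 1.1 Our Contributions

Call $y\in\mathbb C^n$ *$k$-Fourier-sparse* if $y_s=\sum_{j=1}^kc_j\lambda_j^s$ for $0\le s<n$, where $|\lambda_j|=1$. The frequencies may be arbitrarily close and the amplitudes arbitrarily large. Throughout, $0<\varepsilon\le1/2$ and time means bit operations.

**Theorem 1.1.** *Let $k<n$. Given query access to $x\in\mathbb C^n$ with $\|x\|_2\le1$, there is an algorithm that reads $\mathrm{poly}(k,\log n,1/\varepsilon)$ entries, runs in time $2^{O(\log^3(k\log n/\varepsilon))}$, and with probability $0.99$ outputs a $k$-Fourier-sparse $\hat y$ with*
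$$\|x-\hat y\|_2\le\inf_{y\ k\text{-Fourier-sparse}}\|x-y\|_2+\varepsilon .$$
*At the cost of reading all of $x$ and a factor $n$ in time, the algorithm is deterministic and also solves the version with arbitrary $\lambda_j\in\mathbb C$.*

The next two theorems concern data $(t_i,b_i,w_i)$ for $i\in[n]$, with $t_i\in[-1,1]$ and $w_i>0$. The $t_i$ may repeat. All inputs are rationals of at most $B$ bits, where $B\ge\log(nd/\varepsilon)$ and $d\ge2$. We write $\|v\|_p^p=\sum_iw_i|v_i|^p$ and $\|v\|_\infty=\max_i|v_i|$, and we identify a function with its values at the $t_i$. The exponent $p$ is a fixed rational or $\infty$. Put
$$\mathrm{QP}=(dB)^{O(\log^2(dB/\varepsilon))}.$$

**Theorem 1.2.** *Let $0<p\le\infty$ and $m+k\le d$. Consider rational functions, real or complex, with numerator degree at most $m$ and denominator degree at most $k$. In deterministic time $n\cdot\mathrm{QP}$ we can find such a function $\hat r$ with*
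$$\|\hat r-b\|_p\le\inf_r\|r-b\|_p+\varepsilon\|b\|_p .$$

**Theorem 1.3.** *In deterministic time $n\cdot\mathrm{QP}$ we can find a real polynomial $\hat q$ of degree at most $d$ with either of the following guarantees.*

*(a) For $0<p<1$: $\ \|\hat q-b\|_p\le(1+\varepsilon)\min_{\deg q\le d}\|q-b\|_p$.*

*(b) For $|b_i|\le1$ and $\tau\in[0,1]$: $\ \#\{i:|\hat q(t_i)-b_i|\le\tau+\varepsilon\}\ge\max_{\deg q\le d}\#\{i:|q(t_i)-b_i|\le\tau\}$.*

For model reduction, call a rational function *stable* if it has real coefficients and no pole in the closed unit disc. Let $\|\cdot\|_{H_p}$ be the $L_p$ norm for normalized length on the unit circle.

**Theorem 1.4.** *Let $1\le p\le\infty$ and $K\ge1$. Let $G$ be analytic on the closed unit disc, with real Taylor coefficients, $|G|\le1$ and $|G'|\le K$. From $\mathrm{poly}(kK/\varepsilon)$ values of $G$, in deterministic time $\mathrm{poly}(K)\,2^{O(\log^3(k/\varepsilon))}$, we can find a stable $\hat r$ of degree at most $k$ whose error $\|\hat r-G\|_{H_p}$ is within $\varepsilon$ of the infimum over all such functions.*

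Finally, the exponent $2$ in $\mathrm{QP}$ cannot be lowered.

**Theorem 1.5.** *Assume the Exponential Time Hypothesis (ETH), and fix $c>0$ and $0<p<1$. Neither problem in Theorem 1.3 can be solved in time $\mathrm{poly}(n)\,(dB)^{O(\log^{2-c}(dB/\varepsilon))}$. In particular, neither has a fully polynomial approximation scheme.*

These are worst-case complexity results, and the algorithms are not practical. The error in Theorems 1.1, 1.2 and 1.4 is additive, and we prove no lower bound for those three problems. We also leave open whether polynomial time is possible for constant $\varepsilon$.

### 1.2 Our Approach and Comparison to Existing Techniques

| Problem | Earlier guarantees known to us | This paper |
|---|---|---|
| $k$ sinusoids, no gap | Exponential time [CP19], or $\mathrm{poly}(k)$ frequencies and a constant factor [CKPS16, SSWZ23] | Quasi-polynomial time, $k$ frequencies, error $\mathrm{OPT}+\varepsilon$ |
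| Rational least squares, model reduction | Local optimum [GAB08], or exponential time [AVD21] | Quasi-polynomial time |
| Polynomials, $p<1$ or arbitrary outliers | $n^{O(d)}$ by enumeration | $n\cdot\mathrm{QP}$, with a nearly matching lower bound |

The Fourier results in the table are stated in continuous time, where the time–bandwidth product plays the role of $n$.

We optimize over zeros and poles, using the fast multipole method of Greengard and Rokhlin [GR87] to define the states of a dynamic program. Such hierarchical structure is already used for *linear* least squares with known frequencies [WEB24].

Several other ideas are borrowed.

- Dynamic programming over a shifted dissection is due to Arora [Aro98], and the small family of shifts is due to Chan [Cha98].
- Guessing a low-dimensional summary at every cut appears in integer programming [CG07] and subset selection [DK08].
- The rational form of the discrete Fourier transform of an exponential sum underlies [DPP23].
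- Refitting the residual to obtain relative error follows [MMMWZ23].
- The lower bound encodes Boolean variables by residues, as in [SM73]. NP-hardness of exact polynomial reconstruction goes back to [GRS00].

## 2 Technical Overview

### 2.1 From Coefficients to Potentials

Coefficients are poor coordinates for this problem. A bounded rational function can have enormous coefficients that cancel. We work instead with
$$\log r(t)=\log c+\sum_{\text{zeros }z}\log(t-z)-\sum_{\text{poles }z}\log(t-z).$$
This is the potential of at most $d$ unit charges in the plane. An additive error in the potential is a relative error in $r$, whatever the conditioning of the coefficients.

### 2.2 Few Bits Cross Each Cut

Take an interval $J$ and a box around it. The charges inside and outside the box affect the loss jointly through only two functions: the potential of the inside charges outside $J$, and the potential of the outside charges on $J$.

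The data lie on a line, so these functions can vary quickly only near the two endpoints of $J$. A suitable shift keeps all charges at distance $|J|/\mathrm{poly}(dB)$ from the endpoints. Each function is then described by $O(\log(dB))$ expansions, each having $L=O(\log(dB/\varepsilon))$ coefficients of $O(L)$ bits. There are $\mathrm{QP}$ such descriptions, and a dynamic program can try them all.

**Organization.** Section 3 states the general theorem and Section 4 proves it. Section 5 derives Theorems 1.2–1.4. Section 6 proves Theorem 1.1, and Section 7 proves the lower bound.

## 3 Preliminaries

We write $\mathrm i=\sqrt{-1}$, and $C$ denotes a sufficiently large absolute constant. Complex logarithms are compared modulo $2\pi\mathrm i$. That is, $\alpha\approx_\delta\beta$ means $|\alpha-\beta-2\pi\mathrm ij|\le\delta$ for some integer $j$. Irrational quantities are computed to $\mathrm{poly}(d,B)$ bits, which is far finer than any tolerance used below.

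**Setting 3.1.** Let $m,k\ge0$ and $d=m+k+2$. Let $B$ be at least a large constant and at least $\log_2(d/\varepsilon)$. The *nodes* $2^{-B}\le t_1<\dots<t_n\le1$ have gaps at least $2^{-B}$, and can be computed to any precision in polynomial time. The class $\mathcal R$ consists of all $P/Q$ with $\deg P\le m$ and $\deg Q=k$ such that the zeros of $Q$ lie in a set $\Omega$ and avoid the nodes. We allow three cases.

- **(C)** $P$ and $Q$ are complex. Either $\Omega=\mathbb C$, or $\Omega$ is a given union of $O(n)$ closed real intervals whose finite endpoints lie in $[-2^B,2^B]$, at distance at least $2^{-B}$ from the nodes.
- **(R)** $P$ and $Q$ are real, and $\Omega=\mathbb C$.
- **(M)** $P$ and $Q$ are real polynomials in $\mathrm it$. The set $\Omega$ is a given closed disc centered on the imaginary axis and contained in $\{2^{-B}\le|\mathrm{Im}\,z|\le2^B\}$.

**Theorem 3.2.** *In Setting 3.1 there is a finite set $\mathcal Y\subset\mathbb C^n$ with the following properties.*

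1. *For every $r\in\mathcal R$ with $\max_i|r(t_i)|\le2^B$, some $y\in\mathcal Y$ has $|y_i-r(t_i)|\le\varepsilon|r(t_i)|+2^{-B}$ for all $i$.*
2. *Given arbitrary losses $\psi_i:\mathbb C\to\mathbb Q$, a deterministic algorithm finds $\hat y\in\mathcal Y$ minimizing $\sum_i\psi_i(y_i)$, or $\max_i\psi_i(y_i)$. It also finds $\hat r\in\mathcal R$ with $|\hat r(t_i)-\hat y_i|\le\varepsilon|\hat y_i|$ for all $i$.*

*The algorithm uses $n\cdot\mathrm{QP}$ bit operations and evaluations, additions and comparisons of losses.*

A *root* of $P/Q$ is a zero of $P$ or of $Q$. A *factor with location $z$* is one of the following polynomials.

- In case (C): $t-z$.
- In case (R): $t-z$ with $z$ real, or $(t-z)(t-\bar z)$.
- In case (M): $\mathrm i(t-z)$ with $z$ imaginary, or $(t-z)(t+\bar z)$ with $\mathrm{Re}\,z\ge0$.

An *atom* is a factor, or the reciprocal of a factor located in $\Omega$. Its *kind* records the form of the factor and whether it is inverted. Its *potential* is its logarithm, as a function of $t$.

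Every nonzero $r\in\mathcal R$ is a constant $c$ times a product of fewer than $d$ atoms, with $c$ real in cases (R) and (M). Every root $z'$ of an atom located at $z$ satisfies
$$|t-z'|\ge|t-z|\qquad\text{for all }t\ge0.\tag{1}$$

## 4 Minimizing an Arbitrary Loss

### 4.1 Bounding the Roots

Roots can be arbitrarily large, or arbitrarily close to a node. We first remove both possibilities.

**Lemma 4.1.** *There is an integer $T=O(dB)$ such that the following holds. If $r\in\mathcal R$ and $\max_i|r(t_i)|\le2^B$, then some $r'\in\mathcal R$ satisfies:*

- *$|r'(t_i)-r(t_i)|\le2^{-B-1}$ for all $i$;*
- *its constant has modulus in $[2^{-T},2^T]$;*
- *its roots have modulus at most $2^T$ and distance at least $2^{-T}$ from the nodes.*

*Proof.* By adding a tiny real constant to $P$, we may assume that $P$ vanishes at no node. Let $\eta=2^{-10B}$.

Move each root of modulus greater than $1/\eta$ along its ray to modulus $1/\eta$, and compensate with a positive factor in $c$. Since $t-z=-z(1-t/z)$, each move changes the values by a factor $1+O(\eta)$.

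Call a root *close to $t_i$* if it is within $\eta$ of $t_i$. In case (R), replace a close conjugate pair $z,\bar z$ by two real roots at $t_i+|t_i-z|$. This preserves the value at $t_i$ and changes the other values by a factor $1+O(\eta2^B)$.

Now write each root close to $t_i$ as $t_i+\eta\rho e^{\mathrm i\theta}$ with $0<\rho\le1$. We will change only $|c|$ and the radii $\rho$. In case (M) the partner $-\bar z$ moves along with $z$, and it stays at distance at least $2^{-B}$ from the nodes. By the assumptions on $\Omega$, all moves in this proof stay within $\mathcal R$.

Let $r_0$ be the function obtained by setting $|c|$ and all radii to $1$. Then $2^{-T_0}\le|r_0(t_i)|\le2^{T_0}$ with $T_0=11dB$. Let $s_i$ be the product of the radii of the zeros close to $t_i$, divided by the corresponding product for poles. For any choice of $|c|$ and the radii, the value at $t_i$ is
$$|c|\,s_i\,r_0(t_i)\,\bigl(1+O(d\eta2^B)\bigr).\tag{2}$$

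Put $T_1=T_0+3B$, and let $[\,\cdot\,]$ clip a positive number to $[2^{-T_1},2^{T_1}]$. Replace $|c|$ by $[\,|c|\,]$, and replace $s_i$ by
$$s_i'=[\,|c|s_i\,]\big/[\,|c|\,]\ \in\ [2^{-2T_1},2^{2T_1}].$$
This can be realized by radii. Clipping is monotone, so $s_i'<1$ implies $s_i<1$. Then some zero is close to $t_i$, and we give it radius $s_i'$. Likewise, if $s_i'>1$ we give a close pole radius $1/s_i'$. All other radii become $1$.

By (2), $|c|s_i\le2^{T_1}$, so clipping changes $|c|s_i$ by at most $2^{-T_1}$. Each value therefore changes by $O(2^{-3B}+d\eta2^{2B})\le2^{-B-1}$ in total. Take $T=2T_1+10B$. ∎

### 4.2 A Shifted Dissection

Let $\Lambda=2T+4$. Choose an odd integer $\nu$ with $d(\Lambda+1)<\nu=O(d\Lambda)$, and put $\kappa=1/(10\nu)$.

For a *shift* $j\in\{0,\dots,\nu-1\}$ and a level $0\le l\le\Lambda$, consider the grid
$$2^T(-2+j/\nu)+\ell_l\mathbb Z,\qquad \ell_l=2^{T+2-l}.$$
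Call $z$ *clear* if, for every $l$, the number $\mathrm{Re}\,z$ is at distance at least $\kappa\ell_l$ from the level $l$ grid.

**Lemma 4.2.** *For any $d$ points, some shift makes all of them clear.*

*Proof.* For $j\ne j'$, the number $2^l(j-j')/(4\nu)$ is not an integer, because $\nu$ is odd. So the two level $l$ grids are at distance at least $\ell_l/(4\nu)>2\kappa\ell_l$. Each point thus excludes at most one shift per level. ∎

Fix a shift. Start from the level $0$ interval $2^T[-2+j/\nu,\,2+j/\nu)$. Split an interval into halves whenever it contains a node and has level below $\Lambda$. This produces $O(n\Lambda)$ intervals. For an interval $J$ of length $\ell$, let
$$\mathrm{Box}(J)=\{z:\mathrm{Re}\,z\in J,\ |\mathrm{Im}\,z|\le\ell\}.$$
There are three types of interval.

- If $J$ is split, its *region* is the part of $\mathrm{Box}(J)$ with $|\mathrm{Im}\,z|>\ell/2$.
- If $J$ contains no node, its region is all of $\mathrm{Box}(J)$.
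- Otherwise $J$ is a *node leaf*. It has length $2^{-T-2}$ and contains exactly one node.

The box of a node leaf contains no root of the function $r'$ from Lemma 4.1. So each atom of $r'$ is located in exactly one region. A clear point in the region of $J$ is at distance at least $\kappa\ell$ from every node.

### 4.3 Small Nets for Potentials

Set $H=2\Lambda$ and $\delta=\varepsilon/(50dH)$, and let $L=\lceil C\log(d\Lambda/\delta)\rceil=O(\log(dB/\varepsilon))$.

Let $J=[a,b)$ have length $\ell$ and center $c_J$. Its *far piece* is $\{t\in[0,1]:|t-c_J|\ge4\ell\}$. Partition the rest of $[0,1]$ into intervals $I$, the *near pieces*, each inside $J$ or disjoint from it, with
$$|I|\le\min\bigl(\ell/2,\ \kappa\ell+\mathrm{dist}(I,\{a,b\})\bigr).\tag{3}$$
Lengths that grow geometrically away from $a$ and $b$ achieve this with $O(\log(1/\kappa))$ pieces.

Each piece has its own basis.

- On a near piece $I$ with center $c_I$, use $\bigl(2(t-c_I)/|I|\bigr)^j$ for $0\le j\le L$.
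- On the far piece, use $\log(t-c_J)$ and $\bigl(3\ell/(t-c_J)\bigr)^j$ for $0\le j\le L$. In case (M), if $c_J\ge-\ell/2$, also use the same functions of $t+c_J$. Under this condition, $|t+c_J|\ge\frac34|t-c_J|\ge3\ell$ on the far piece.

Let $\mathcal N_J$ be the set of functions whose coefficients on every piece lie in $2^{-L}\mathbb Z[\mathrm i]$ and have modulus at most $Cd\Lambda$. Then
$$|\mathcal N_J|=2^{O(L^2\log(1/\kappa))}=\mathrm{QP}.\tag{4}$$

**Lemma 4.3.** *Let $U$ be a constant of modulus $O(\Lambda)$ plus the potentials of at most $d$ atoms, whose locations are clear and have modulus at most $2^T$.*

*(a) If all locations are in $\mathrm{Box}(J)$, then $U\approx_\delta f$ on $[0,1]\setminus J$ for some $f\in\mathcal N_J$.*

*(b) If every location has $\mathrm{Re}\,z\notin J$ or $|\mathrm{Im}\,z|>\ell/2$, then $U\approx_\delta f$ on $[0,1]\cap J$ for some $f\in\mathcal N_J$.*

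*If both hypotheses hold, one $f$ works on all of $[0,1]$.*

*Proof.* The pieces can be treated independently, which gives the last claim.

Let $I$ be a near piece in the relevant set, and let $z$ be a location. Either $|\mathrm{Im}\,z|>\ell/2$, or an endpoint of $J$ separates $\mathrm{Re}\,z$ from $I$. By (1), (3) and clearness, each root $z'$ of the atom satisfies $|z'-c_I|\ge\max(|I|,\kappa\ell)$. For $t\in I$, the expansion
$$\log(t-z')=\log(c_I-z')-\sum_{j\ge1}\frac1j\Bigl(\frac{t-c_I}{z'-c_I}\Bigr)^j$$
therefore has ratio at most $1/2$ and constant term $O(\Lambda)$.

The far piece occurs only in (a). For $z'\in\{z,\bar z\}$ we have $|z'-c_J|\le1.2\ell$, and we use
$$\log(t-z')=\log(t-c_J)-\sum_{j\ge1}\frac1j\Bigl(\frac{z'-c_J}{t-c_J}\Bigr)^j.$$
In case (M), $\mathrm{Re}\,z\ge0$ forces $c_J\ge-\ell/2$, and we expand the root $-\bar z$ about $-c_J$. All ratios are again at most $1/2$.

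Truncating after $L$ terms costs $O(d2^{-L})$ in total, and leaves coefficients of size $O(d\Lambda)$. The basis functions are bounded by $O(\Lambda)$, so rounding the coefficients costs $O(L\Lambda2^{-L})$. The sum of the two errors is at most $\delta$. ∎

We also need finitely many atoms. Tile $\mathrm{Box}(J)$ with squares of side $\delta\kappa\ell/10$, and discard those within $\kappa\ell/2$ of a node. For each remaining square and each kind, select one atom of that kind located in the square, if there is one. These $2^{O(L)}$ atoms are the *candidates* of $J$.

By (1), every atom with a clear location in the region of $J$ has a candidate of the same kind whose potential agrees with its own to within $\delta$ at every node.

### 4.4 The Dynamic Program

Attach to each region a balanced binary tree with $d$ leaves, called *slots*. A split interval has three children: its two halves, and the root of the slot tree of its region. An interval with no node is itself the root of its slot tree.

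The resulting tree has $O(nd\Lambda)$ vertices, and at most $H$ vertices on any path from the root. Each vertex $v$ belongs to an interval $J(v)$.

A *label* at $v$ consists of counts $m_v\le m$ and $k_v\le k$, and functions $f_v,g_v\in\mathcal N_{J(v)}$. The counts record the zeros and poles below $v$. The function $f_v$ stands for their potential, and $g_v$ for the potential of everything else. Labels obey the following special rules.

- A slot holds one candidate or is empty. Its counts and its $f_v$ are the exact degrees and the exact potential of its content.
- A node leaf has counts $(0,0)$.
- Any vertex with counts $(0,0)$ has $f_v=0$.
- The root has $k_v=k$, and its $g_v$ is a constant $\gamma$. Here $\gamma$ ranges over a $\delta$-net of the values $\log c$ with $2^{-T}\le|c|\le2^T$, where $c$ is real in cases (R) and (M).

At each internal vertex $v$, with children $w$, we test the relations
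$$f_v\approx\sum_wf_w\quad\text{at the nodes not below }v,\tag{5}$$
$$g_w\approx g_v+\sum_{w'\ne w}f_{w'}\quad\text{at the nodes below }w.\tag{6}$$
The test, given in Section 4.5, accepts whenever the relations hold to within $4\delta$. It accepts only if they hold to within $10\delta$.

A labeling is *consistent* if every test accepts. It then defines two objects:

- the function $\hat r\in\mathcal R$ equal to $e^\gamma$ times the product of the atoms in the slots;
- the vector $y$ with $y_i=\exp(g_v(t_i))$, where $v$ is the leaf of $t_i$, rounded with relative error at most $\varepsilon/100$.

Let $\mathcal Y$ be the set of these vectors, over all shifts and all consistent labelings.

**Lemma 4.4.** *Every consistent labeling satisfies $|\hat r(t_i)-y_i|\le\varepsilon|y_i|$ for all $i$.*

*Proof.* Let $F_v$ be the sum of the potentials in the slots below $v$. Let $G_v$ be $\gamma$ plus the sum over the other slots. These functions satisfy (5) and (6) exactly.

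Let $a_v$ be the number of vertices with nonzero counts in the subtree of $v$. The whole tree has at most $dH$ such vertices. We have $f_v=F_v$ at leaves and wherever $a_v=0$. Induction with (5) gives $f_v\approx_{10\delta a_v}F_v$ at the nodes not below $v$.

Now apply (6) along the path from the root to the leaf $v$ of $t_i$. The subtrees hanging off this path are disjoint. So $g_v(t_i)$ differs from $G_v(t_i)=\log\hat r(t_i)$ by at most $10\delta(H+dH)\le0.3\varepsilon$. Exponentiating proves the claim. ∎

**Lemma 4.5.** *The set $\mathcal Y$ satisfies part 1 of Theorem 3.2.*

*Proof.* Take $r'$ from Lemma 4.1, and a shift that makes the locations of its atoms clear. Put each atom in its own slot of the region containing it. Define the counts, $F_v$ and $G_v$ from these atoms and the constant of $r'$.

At a slot, use the matching candidate. At any other vertex, Lemma 4.3 gives $f_v\approx_\delta F_v$ at the nodes not below $v$. Part (a) suffices for this, except in the slot tree of a split interval, where both parts apply. We take $f_v=0$ when the counts vanish.

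If $v$ has nodes below it, then $v$ is an interval $J$, and the atoms in $G_v$ lie outside $\mathrm{Box}(J)$. Part (b) gives $g_v\approx_\delta G_v$ at those nodes. At the root we use the nearest $\gamma$. If $v$ has no nodes below it, $g_v$ plays no role.

Each relation involves at most four labels, so it holds to within $4\delta$. The labeling is therefore consistent, and $|y_i-r'(t_i)|\le\varepsilon|r'(t_i)|$. Lemma 4.1 completes the proof. ∎

### 4.5 Putting It All Together

*Proof of Theorem 3.2.* By Lemmas 4.4 and 4.5, it remains to describe the test and bound the running time.

Split each near piece of $J$ into $2^{CL}$ equal cells. Split the far piece into intervals on which $|t-c_J|$ changes by a factor of at most $1+2^{-CL}$. This gives $2^{O(L)}$ cells. Between two nodes in the same cell, every function in $\mathcal N_J$ changes by at most $\delta$, and so does the potential of every candidate of $J$.

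At a vertex, take the common refinement of these partitions for its own interval and those of its children. Find one node in each nonempty cell by binary search. Evaluate (5) and (6) at these nodes to accuracy $\delta$, and accept if all discrepancies are at most $5\delta$. This test has the two required properties and takes time $2^{O(L)}$.

Process the tree from the leaves up. For each vertex and label, store the least loss of a consistent labeling of its subtree. The leaf of $t_i$ contributes $\psi_i(y_i)$. At an internal vertex, enumerate the labels of its at most three children, and combine their losses by a sum or a maximum.

By (4), each vertex takes time $\mathrm{QP}$. There are $O(nd\Lambda)$ vertices and $\nu$ shifts. Backtracking recovers $\hat y$ and $\hat r$. ∎

The function $\hat r$ is returned in factored form with $\mathrm{poly}(d,B)$ bits. Its roots are at distance $2^{-O(dB)}$ or more from the nodes.

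## 5 Rational and Polynomial Regression

### 5.1 Additive Error Approximation

**Lemma 5.1.** *In Setting 3.1, take at most $2^B$ data points at the nodes, with weights in $[2^{-B},2^B]$. For fixed $0<p\le\infty$, in time $\mathrm{QP}$ per data point we can find $\hat r\in\mathcal R$ with*
$$\|\hat r-b\|_p\le\inf_{r\in\mathcal R}\|r-b\|_p+\varepsilon\|b\|_p.$$

*Proof.* Scale so that $\|b\|_p=\Theta(1)$. Put $\theta=\min(p,1)$, so that $\|\cdot\|_p^\theta$ obeys the triangle inequality.

Since $0\in\mathcal R$, we need only compete with functions $r$ that have $\|r-b\|_p\le\|b\|_p$. These satisfy $\|r\|_p=O(1)$ and $|r(t_i)|\le2^{O(B)}$.

Apply Theorem 3.2 with accuracy $\varepsilon'$, and with a large multiple of $B$ in place of $B$. Use the losses $w_i|y-b_i|^p$, finely rounded and added over data points at the same node. For $p=\infty$, use $|y-b_i|$ and maxima. If $y\in\mathcal Y$ corresponds to $r$, then
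$$\|\hat y-b\|_p^\theta\le\|y-b\|_p^\theta+O(\varepsilon'^\theta)\le\|r-b\|_p^\theta+O(\varepsilon'^\theta).$$
Hence $\|\hat y\|_p=O(1)$ and $\|\hat r-\hat y\|_p=O(\varepsilon')$. Choose $\varepsilon'$ to be a small multiple of $\varepsilon^{1/\theta}$. ∎

Theorem 1.2 follows by mapping $[-1,1]$ affinely onto $[1/2,1]$ and trying each denominator degree up to $k$.

### 5.2 Relative Error and Outliers

*Proof of Theorem 1.3.* (a) Interpolation detects and solves the case $\mathrm{OPT}=0$. Otherwise, some set of at most $d+2$ data points lies on no polynomial of degree at most $d$. Their divided difference, or the difference of two values at one node, is a nonzero rational of $\mathrm{poly}(d,B)$ bits. Hence $\mathrm{OPT}\ge2^{-\mathrm{poly}(d,B)}$.

Start from $q_0=0$. Apply Lemma 5.1 with $k=0$ and accuracy $\varepsilon/4$ to the residual $b-q_j$, and add the result to $q_j$ to get $q_{j+1}$. The errors $e_j=\|b-q_j\|_p$ satisfy $e_{j+1}\le\mathrm{OPT}+\varepsilon e_j/4$. Therefore
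$$e_j\le\frac{\mathrm{OPT}}{1-\varepsilon/4}+4^{-j}\|b\|_p,$$
and $\mathrm{poly}(d,B)$ rounds suffice.

(b) Take an optimal $q$. Its values are at most $2$ in modulus at the nodes where it fits a data point. Replace it by the interpolant of least degree of those values. By the Lagrange formula, $|q|\le2^{O(dB)}$ on $[-1,1]$.

Apply Theorem 3.2 with $O(dB)$ in place of $B$ and with accuracy $\varepsilon'=\varepsilon/8$. Charge one unit for each data point with $|y-b_i|>\tau+3\varepsilon'$. The vector corresponding to $q$ pays nothing at the points that $q$ fits. Wherever $\hat y$ pays nothing, we have $|\hat y_i|\le5$, and so $|\hat q(t_i)-b_i|\le\tau+8\varepsilon'$. ∎

### 5.3 Model Reduction

We use the following Bernstein inequality [BE96]. If $r$ has degree at most $k$ and all its poles lie in $\{|z|\ge1+\eta\}\cup\{\infty\}$, where $0<\eta\le1$, then
$$\|r'\|_{H_\infty}\le D\|r\|_{H_\infty},\qquad D=3k/\eta .$$

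*Proof of Theorem 1.4.* Let $\eta=\varepsilon/K$. Integral means of an analytic function increase with the radius. So replacing a stable $r(z)$ by $r(z/(1+\eta))$ raises its error by at most $K\eta=\varepsilon$. We may therefore restrict the poles to $\{|z|\ge1+\eta\}\cup\{\infty\}$.

For such an $r$, we have $|r|\ge\|r\|_{H_\infty}/2$ on an arc of length $1/D$. Thus $\|r'\|_{H_\infty}=O(D^2)\|r\|_{H_p}$.

Let $N$ be an even integer of size about $CD^2/\varepsilon$. Sample the circle at the $N$ points $e^{\mathrm i\theta}$ with $\theta$ an odd multiple of $\pi/N$. The sampled and true errors differ by at most $\varepsilon(1+\|r\|_{H_p})$. This is $O(\varepsilon)$ whenever either error is $O(1)$. By conjugate symmetry, the samples on the upper half circle suffice.

Substitute $z=(1+\mathrm iNt)/(1-\mathrm iNt)$. The samples become nodes $t=\tan(\theta/2)/N\in(0,1)$. The pole region becomes the disc with diameter
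$$\Bigl\{-\mathrm iv/N:\ \tfrac{\eta}{2+\eta}\le v\le\tfrac{2+\eta}{\eta}\Bigr\}.$$
This is case (M) with $m=k$ and $B=O(\log N)$. Functions of lower degree are included by cancellation.

Lemma 5.1 gives error $O(\varepsilon)$ above the infimum in time $N\cdot\mathrm{QP}\le\mathrm{poly}(K)2^{O(\log^3(k/\varepsilon))}$. Rescale $\varepsilon$. ∎

## 6 Active Sparse Fourier Regression

### 6.1 Reduction to Rational Regression

Let $\omega$ range over the $n$th roots of unity, and let $\mathsf Fx(\omega)=n^{-1/2}\sum_sx_s\omega^s$. The map $\mathsf F$ is unitary. In this section, norms of rational functions are unweighted norms of their values at the $\omega$.

If $y_s=\sum_jc_j\lambda_j^s$ and no $\lambda_j^n$ equals $1$, then
$$\mathsf Fy(\omega)=n^{-1/2}\sum_{j=1}^k\frac{c_j(1-\lambda_j^n)}{1-\lambda_j\omega}.\tag{7}$$
Let $\mathcal F$ be the class of $P/Q$ with $\deg P<\deg Q\le k$ whose poles lie on the unit circle and avoid the $\omega$. By (7) and partial fractions, the transforms of $k$-Fourier-sparse signals and the value vectors of $\mathcal F$ have the same closure.

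Given a function in $\mathcal F$ returned by our algorithm, we separate repeated poles by $2^{-\mathrm{poly}(k,B)}$ and read off $\lambda_j$ and $c_j$ from (7). This takes $\mathrm{poly}(k,B)$ time and adds negligible error.

To reach Setting 3.1, substitute
$$z=e^{\mathrm i\pi/n}\,\frac{u-\mathrm i}{u+\mathrm i},\qquad u=n(4t-2).$$
The roots of unity become nodes in $[1/4,3/4]$ with gaps $\Omega(n^{-2})$. Apart from those with a pole at $e^{\mathrm i\pi/n}$, which are limits of the others, the functions in $\mathcal F$ become $(u+\mathrm i)\tilde r(t)$. Here $\tilde r$ ranges over case (C) with $m=k-1$ and $\Omega=\mathbb R$.

The factor $u+\mathrm i$ contributes weights $u^2+1$. So Lemma 5.1 solves least squares over $\mathcal F$, with $B=O(\log(n/\varepsilon))$. Taking $\Omega=\mathbb C$ handles arbitrary $\lambda_j$. This proves the deterministic part of Theorem 1.1.

### 6.2 Localizing the Spectrum

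To avoid reading all of $x$, we show that a function in $\mathcal F$ is concentrated near its poles, however large its residues are. For a set $Z$ of poles of $r$, let $r_Z$ be the sum of the principal parts of $r$ at $Z$.

**Lemma 6.1.** *Let $A=Ck^4$, and let $r\in\mathcal F$ satisfy $|r(\omega)|\le1$ for all $\omega$. Let $Z$ be a set of poles at distance at least $A/n$ from all other poles. If $|z|=1$ and $\mathrm{dist}(z,Z)\ge A/n$, then*
$$|r_Z(z)|\le\frac{A}{n\,\mathrm{dist}(z,Z)}.$$

*Proof.* The claim is vacuous unless $n\ge A/2$. Write $r=P/Q$ in lowest terms.

On the circle, $|P|^2-4|Q|^2$ is a trigonometric polynomial of degree at most $k$, and it is negative at every $\omega$. So the set where $|r|>2$ consists of at most $k$ *bad arcs*. Each has length at most $2\pi/n$, and together they contain all poles.

For a bad arc $I$, let $I^*$ be the concentric arc of length $4\pi k/n$. On at least half of $I^*$ we have $\log|r|\le\log2$. The function $\log|z-a|$ has mean oscillation $O(1)$ on every arc, uniformly in $a\in\mathbb C$. Hence $\log|r|$ has mean oscillation $O(k)$ on $I^*$, and its mean there is at most $O(k)$. It follows that
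$$\int_I\log|r|=O(k)\,|I^*|=O(k^2/n).$$

The function $r$ has no poles off the circle, including at infinity. So on both sides of the circle, $\log|r|$ is at most its Poisson integral. For $|z|\le2$, the Poisson kernel at $\zeta$ is $O(1/|z-\zeta|)$. Therefore $|r(z)|=O(1)$ whenever $|z|\le2$ and $z$ is at distance at least $k^3/n$ from the bad arcs.

Put a disc of radius $10k^3/n$ at the center of each bad arc. The boundary of their union has length $O(k^4/n)$, and $r=O(1)$ on it. Each component has diameter at most $A/(2n)$, so the components that meet $Z$ contain no other poles. Cauchy's formula over the boundaries of these components gives
$$r_Z(z)=\frac1{2\pi\mathrm i}\oint\frac{r(\zeta)}{z-\zeta}\,d\zeta .$$
On the contour $|z-\zeta|\ge\mathrm{dist}(z,Z)/2$, and the bound follows. ∎

Summing over $\omega$ gives two estimates, valid for every $r\in\mathcal F$, every $Z$ as in the lemma, and every $W\ge A$:
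$$\|r\|_1=O(kA\log n)\,\|r\|_2,\qquad \sum_{\mathrm{dist}(\omega,Z)\ge W/n}|r_Z(\omega)|^2=O(kA^2/W)\,\|r\|_2^2 .\tag{8}$$
For the first, take $Z$ to be all poles, and bound the $O(kA)$ values near them by $\|r\|_2$.

### 6.3 The Query Algorithm

**Imported Theorem (sparse Fourier transform [GGI+02, GMS05]).** *Given query access to $x\in\mathbb C^n$ with $\|x\|_2\le1$, and an integer $s$, one can find an $s$-sparse vector $h$ in time $\mathrm{poly}(s,\log n)$ such that, with probability $0.99$,*
$$\|\mathsf Fx-h\|_2^2\le\min_{h'\ s\text{-sparse}}\|\mathsf Fx-h'\|_2^2+1/s .$$

The best $(s+1)$-sparse squared error is at most $1/s$ below the best $s$-sparse one. So correcting one coordinate of $h$ gains at most $2/s$, which means $\|\mathsf Fx-h\|_\infty^2\le2/s$. Also $\|h\|_2\le3$.

*Proof of Theorem 1.1.* Let $\xi$ be a small multiple of $\varepsilon^2$, and compute $h$ with $s=\lceil(kA\log n/\xi)^2\rceil$. These are the only queries. If $r\in\mathcal F$ and $\|r\|_2=O(1)$, the first bound in (8) gives $|\langle\mathsf Fx-h,r\rangle|=O(\xi)$. Hence
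$$\|\mathsf Fx-r\|_2^2=\|h-r\|_2^2+\|x\|_2^2-\|h\|_2^2+O(\xi).\tag{9}$$
Near-minimizers of either error have norm $O(1)$. So it suffices to minimize $\|h-r\|_2$ to within $O(\xi)$. If $h=0$, we return $0$.

Let $W=kA^2/\xi^2$, and let $N_j$ be the set of points of the circle within $jW/n$ of the support of $h$.

*The poles can be confined to $N_{2k}$.* Let $r\in\mathcal F$ have norm $O(1)$. For some $0\le j\le k$, the layer $N_{2j+2}\setminus N_{2j}$ contains no pole. Let $Z$ be the set of poles in $N_{2j}$, and apply (8) to $Z$ and to its complement. On $N_{2j+1}$, the function $r-r_Z$ has norm $O(\xi)$. Off $N_{2j+1}$, the vector $h$ vanishes and $r_Z$ has norm $O(\xi)$. Thus
$$\|h-r_Z\|_2\le\|h-r\|_2+O(\xi).$$

*The nodes can be confined to $N_{2k+2}$.* Choose a union of arcs $\Omega$ with $N_{2k}\subseteq\Omega\subseteq N_{2k+1}$, whose endpoints are midway between roots of unity. If all poles of $r$ lie in $\Omega$, then by (8) its norm off $N_{2k+2}$ is $O(\xi)\|r\|_2$. This is at most $O(\xi)$ times its norm on $N_{2k+2}$. So dropping the other nodes changes the error by $O(\xi)$ whenever the remaining error is $O(1)$.

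Only $O(skW)$ nodes remain. Apply Lemma 5.1 to them with accuracy $\xi$, using the substitution of Section 6.1 and the image of $\Omega$. This takes time $2^{O(\log^3(k\log n/\varepsilon))}$. By (9), the resulting signal has squared error at most $\mathrm{OPT}^2+O(\xi)\le(\mathrm{OPT}+\varepsilon)^2$. ∎

## 7 Lower Bounds for Polynomial Regression

We use ETH in the following standard form [IPZ01]. There is no $2^{o(M)}$ time algorithm for 3-SAT on $M$ variables, even if each variable occurs in $O(1)$ clauses.

**Lemma 7.1.** *Given such a formula, let $d=\lceil\sqrt M\rceil$. There is $R=2^{O(\sqrt M\log M)}$ such that, in time $\mathrm{poly}(R)$, we can construct $O(M)$ integer nodes $0\le t\le\mathrm{poly}(M)$ and lists $S_t\subseteq\mathbb Z\cap[-R,R]$, each of size at least $2$, with the following properties.*

- *If the formula is satisfiable, some $q$ of degree at most $d$ has $q(t)\in S_t$ at every node.*
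- *Otherwise, every real $q$ of degree at most $d$ has $\mathrm{dist}(q(t),S_t)>1/(4R)$ at some node.*

*Proof.* Color the variables with $O(1)$ colors, so that variables in a common clause have different colors. Split the color classes into $O(\sqrt M)$ groups of size at most $d+1$.

Give group $g$ its own prime $\pi_g$ with $d<\pi_g\le\mathrm{poly}(M)$, and put $\Pi=\prod_g\pi_g$. Name the variables of group $g$ by pairs $(g,i)$ with $0\le i\le d$.

By the Chinese remainder theorem, we can give each clause its own node $t$ with $d<t\le\mathrm{poly}(M)$, such that $t\equiv i\pmod{\pi_g}$ for each variable $(g,i)$ of the clause. Let $\Gamma=(d+1)\,t_{\max}^d$, where $t_{\max}$ is the largest node. At every node, $\Gamma$ bounds the sum of the absolute values of the Lagrange polynomials for $0,\dots,d$. Put $R=\Gamma\Pi$.

The nodes $0,\dots,d$ receive the list $\{0,\dots,\Pi-1\}$. A clause node receives all integers $y\in[-R,R]$ that satisfy the clause when $(g,i)$ is read as "$\pi_g$ divides $y$".

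Suppose $q$ has degree at most $d$ and integer values at $0,\dots,d$. Then $q$ is integer-valued and $d!\,q\in\mathbb Z[t]$. Since $\pi_g>d$,
$$t\equiv i\pmod{\pi_g}\quad\Longrightarrow\quad q(t)\equiv q(i)\pmod{\pi_g}.\tag{10}$$

Given a satisfying assignment, choose $q(i)\in\{0,\dots,\Pi-1\}$ divisible by $\pi_g$ exactly when $(g,i)$ is true. By (10), $q$ meets every list.

Conversely, suppose $q$ is within $1/(4R)$ of every list. Round its values at $0,\dots,d$ to integers, and interpolate to get $\tilde q$. This moves each value by at most $1/4$, so $\tilde q$ meets every list exactly. By (10), setting $(g,i)$ true when $\pi_g$ divides $\tilde q(i)$ satisfies the formula. ∎

*Proof of Theorem 1.5.* Use the data points $(t,s)$ with $s\in S_t$, rescaled to $[-1,1]^2$. We describe the gaps before rescaling.

For problem (b), take $\tau=0$ and slack $1/(4R)$. A polynomial can fit at most one point per node. So the output fits a point at every node exactly when the formula is satisfiable.

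For problem (a), fix a list $S$. Let the probability vector $w$ on $S$ maximize $\sum_{s,s'}w_sw_{s'}|s-s'|^p$, and let $E\in[1/2,2R]$ be the maximum. Put
$$\phi(y)=\sum_sw_s|y-s|^p.$$
The optimality conditions give $\phi\le E$ on $S$, with equality on the support of $w$. The function $\phi$ is concave between consecutive support points and grows outside their hull. So $\phi\ge E$ everywhere, and $\phi=E$ on all of $S$.

Between consecutive points of $S$ we have $\phi''\le-p(1-p)(2R)^{p-2}$. Outside the hull and within distance $1$ of it, $|\phi'|\ge p(2R+1)^{p-1}$. Hence
$$\phi(y)\ge E+\Omega(R^{-2})\min\bigl(1,\mathrm{dist}(y,S)\bigr).$$
Use these weights at each node. By Lemma 7.1, $\mathrm{OPT}^p$ equals $\sum_tE_t$ if the formula is satisfiable. Otherwise it is larger by $\Omega(R^{-3})$.

The weights can be computed. For a real vector $v$ on the integers with sum zero,
$$-\sum_{s,s'}v_sv_{s'}|s-s'|^p=c_p\int_{\mathbb R}\Bigl|\sum_sv_se^{\mathrm is\theta}\Bigr|^2\frac{d\theta}{|\theta|^{1+p}}=\Omega(\|v\|_2^2),$$
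with $c_p>0$. So the maximization is strongly concave, and in time $\mathrm{poly}(R)$ we find positive rational weights within $R^{-C}$ of $w$. They change $\phi$ everywhere by a factor $1+O(R^{2-C})$, which preserves the gap.

In both cases $d=O(\sqrt M)$, while $B$, $\log n$ and $\log(1/\varepsilon)$ are all $O(\sqrt M\log M)$. An algorithm with the stated running time would decide satisfiability in time $2^{o(M)}$. ∎
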